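\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAs}{Theorem A*}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
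\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\dd}{\mathrm d}
\newcommand{\MT}{\mathsf{MT}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\KU}{\mathrm{KQ}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\BHomeo}{BHomeo}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lab}{Lab}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

\title[Aspherical manifolds and graph homology]{Moduli Spaces of Aspherical Manifolds and Graph Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

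\begin{document}

\begin{abstract}
We study the classifying space $\BDiff_\partial(X\times D^2)$, where $X$ is a compact oriented aspherical manifold of even dimension at least six with non-empty boundary. Assuming the Novikov conjecture for $\pi=\pi_1X$, we express all of its higher rational homotopy groups in terms of the hermitian $K$-theory of $\Z[\pi]$ and the homology of a complex of graphs with edges labelled by $\pi$. A version with tangential structures holds with no assumption on $\pi$. As special cases we obtain the higher rational homotopy groups of the moduli spaces of smooth and of topological solid tori, and of the space of long unknots of codimension two, in even dimensions at least eight.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Galatius and Randal-Williams \cite{GRW14,GRW17} computed the homology of moduli spaces of even-dimensional manifolds in the limit of large genus, and Botvinnik and Perlmutter \cite{BP} did the same for odd-dimensional handlebodies. A principal use of these stable theorems has been to study manifolds of genus zero, beyond the range in which pseudoisotopy theory applies. For discs this was done in \cite{We21,Ku,Kr,KrRW,KRW25}, and it led Randal-Williams \cite{RW} to propose a description of $\pi_*\BDiff_\partial(D^d)\otimes\Q$ in all degrees, using Kontsevich's graph complex.

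The calculation of Farrell and Hsiang \cite{FH} which began this subject covers aspherical manifolds as well as discs, in degrees up to about $d/3$. With infinite fundamental group, progress has concentrated on the solid torus $S^1\times D^{d-1}$. Bustamante and Randal-Williams \cite{BRW}, and then Lobo Fernandes and Mu\~noz-Ech\'aniz \cite{LM}, computed the rational homotopy of its moduli space in ranges which are linear in $d$. Budney and Gabai \cite{BG} found infinitely many independent classes in degree $d-3$; see also \cite{Wat,Ir}. In this paper we give a formula in all degrees, for the solid torus and for aspherical manifolds with arbitrary fundamental group.

\subsection{Main Theorem}
Throughout, $d=2n\geq 8$, and $X$ is a compact, connected, oriented, aspherical smooth manifold of dimension $d-2$ with $\partial X\neq\emptyset$. We put
$$M=X\times D^2,\qquad \pi=\pi_1M.$$
Examples are the handlebodies $(S^1\times D^{d-1})^{\natural g}$, and $K\times D^m$ for any closed oriented aspherical manifold $K$ of dimension $d-m$ with $m\geq3$. Every group with a finite classifying space occurs as $\pi$ once $d$ is large. Homology has rational coefficients unless we say otherwise.

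A \emph{graph} is finite and connected, with all vertices of valence at least three. Loops and multiple edges are allowed. Let $\Gamma$ have $v$ vertices and $e$ edges. Let $\Lab(\Gamma)$ be the set of labellings of its directed edges by elements of $\pi$, such that reversing an edge inverts its label. The group $\pi^v$ acts on this set: the label $g$ of an edge from $x$ to $y$ becomes $h_xgh_y^{-1}$. Let $\det\Gamma$ be the sign representation of the set of edges, placed in degree $(d-1)e-dv$. Define
\begin{equation}\label{eq:GC}
\GC_d(\pi)=\bigoplus_{[\Gamma]}\Big(\det\Gamma\otimes C_*\big(\pi^v;\Q[\Lab(\Gamma)]\big)\Big)_{\mathrm{Aut}\,\Gamma},
\end{equation}
where $C_*$ is the normalized bar complex. This bar complex computes the homology of $\Map(\Gamma,M)$. The differential of \eqref{eq:GC} is $\partial+\delta$. Here $\partial$ is the bar differential and $\delta$ is the sum over all ways of splitting a vertex in two. The new edge is labelled by $1$ and is placed first in the ordering, and $\pi^v\to\pi^{v+1}$ is the diagonal. For $\pi=1$ this is Kontsevich's even graph complex \cite{Ko}. Labelled trivalent graphs of this kind appear in \cite{GL}.

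Let $U$ be the stable isometry group of hyperbolic $(-1)^n$-quadratic forms over $\Z[\pi]$, with the involution $g\mapsto g^{-1}$. Its hermitian $K$-groups are $\KU_k(\Z[\pi])=\pi_k(BU^+)$.

\begin{thmA}
Suppose that $\pi$ satisfies the Novikov conjecture. For every $k\geq2$ there is an exact sequence
\begin{multline*}
0\longrightarrow\bigoplus_{i}H_i(\pi)\otimes\pi_{k+d-i}SO(d)\longrightarrow
\big(\KU_{k+1}(\Z[\pi])\otimes\Q\big)\oplus H_k(\GC_d(\pi))\\
\longrightarrow\pi_k\BDiff_\partial(M)\otimes\Q\longrightarrow0.
\end{multline*}
\end{thmA}

The graph homology begins in degree $d-3$, where it is spanned by labelled theta graphs.

\subsection{Solid tori and long knots}
The orbits of $\Z^v$ on $\Z$-valued labellings are the elements of $H^1(\Gamma;\Z)$. Let $\GC_d^\times\subset\GC_d(\Z)$ be the summand on which this element is non-zero. Put
$$D_k=H_k(\GC_d(1))\oplus\begin{cases}\Q&\text{if } k\geq d-1\text{ and }k\equiv d-1\bmod4,\\0&\text{otherwise.}\end{cases}$$

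\begin{corB}
For even $d\geq8$ and all $k\geq2$ there are isomorphisms
\begin{align*}
\pi_k\BDiff_\partial(S^1\times D^{d-1})\otimes\Q&\cong H_k(\GC_d^\times)\oplus D_k\oplus D_{k-1},\\
\pi_k\BHomeo_\partial(S^1\times D^{d-1})\otimes\Q&\cong H_k(\GC_d^\times).
\end{align*}
The last group is either zero or infinite-dimensional.
\end{corB}

In codimension at least three, the rational homotopy of spaces of long knots is given by graph complexes \cite{FTW}. That calculation rests on embedding calculus, whose convergence theorem does not cover codimension two.

\begin{corC}
For even $d\geq8$ and all $k\geq2$, the homotopy groups based at the unknot are
$$\pi_k\Emb_\partial(D^{d-2},D^d)\otimes\Q\cong H_k(\G C_d^\times)\oplus D_{k-1}.$$
\end{corC}

\subsection{Tangential structures}
Let $\theta:M\to BO(d)$ classify $TM$. A $\theta$-structure on a $d$-manifold $N$ is then a bundle map $TN\to TM$. Let $\BDiff^\theta_\partial(M)$ be the component of the identity in the homotopy quotient $\Bun_\partial(TM,TM)/\!/\Diff_\partial(M)$. Theorem A is a consequence of the following result, which needs no hypothesis on $\pi$.

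\begin{thmAs}
For every $k\geq2$ there is an isomorphism
$$\pi_k\BDiff_\partial^\theta(M)\otimes\Q\;\cong\;\big(\KU_{k+1}(\Z[\pi])\otimes\Q\big)\oplus H_k(\GC_d(\pi)).$$
\end{thmAs}

\begin{remark}
We do not treat closed manifolds or odd dimensions. The factor $D^2$ is used in Lemma \ref{lem:pi0} and Section \ref{sec:trees}. The bound $\mathrm{cd}\,\pi\leq d-3$, which follows from $\partial X\ne\emptyset$, is used in Lemma \ref{lem:vanishing}.
\end{remark}

\subsection{Stable moduli spaces and outline of the proof}
We add infinitely many summands $S^n\times S^n$ to $M$ and obtain a stable moduli space $\cM$ of $\theta$-manifolds. It carries a local system $H$ of free $\Q[\pi]$-modules, the middle homology of the universal cover. Let $\cG(H)$ be the version of \eqref{eq:GC} in which graphs may also have hairs labelled by $H$. Most of the paper is spent on the following theorem.

\begin{thmD}
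For every $k\geq2$ there is an isomorphism
$$\pi_k\cM\otimes\Q\cong\big(\KU_{k+1}(\Z[\pi])\otimes\Q\big)\oplus H_k(\cG(H)).$$
\end{thmD}

Up to a shift, $\cG(H)$ is a differential graded Lie algebra, and the isomorphism is induced by a Maurer--Cartan form on $\cM$ with values in it. The coefficients of trees in this form come from Chen's formal connections \cite{Ch}. The other coefficients are found by obstruction theory, one loop order at a time. The theorem of Galatius and Randal-Williams is used twice: to show that the obstruction groups vanish, and to show that the resulting map is an equivalence.

We carry out the construction compatibly for all non-empty unions of $r$ disjoint infinite families of summands. These moduli spaces form an $r$-cube with its initial vertex removed, and the missing vertex is the moduli space of $M$. Multiple disjunction \cite{GK} recovers this vertex from the others as $r\to\infty$. On the algebraic side the same limit removes all hairs, and Theorem A* follows.

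\begin{remark}
For $\pi=1$, Theorem A gives the answer proposed in \cite{RW}. In that case the twisted cohomology of $\cM$ and its relation to discs are due to Kupers and Randal-Williams \cite{KRW20a,KRW20b,KRW25}, whose methods we follow in Section \ref{sec:spaces}. The corresponding graph Lie algebras were studied by Felder, Naef and Willwacher \cite{FNW}. Our use of a reflection to remove the one-loop obstruction is modelled on Fresse and Willwacher \cite{FW}.

The simply connected arguments rely on homological stability, Borel's vanishing theorem and semisimplicity, none of which is available for general $\pi$. We work directly in infinite genus. In their place we use a filtration by support at infinity (Lemma \ref{lem:infinity}), a theorem of Djament \cite{Dj}, and a detection lemma (Lemma \ref{lem:detect}).
\end{remark}

\subsection{Organization}
Section \ref{sec:spaces} constructs the moduli spaces and collects the geometric input. Section \ref{sec:graphs} defines the graph Lie algebras. The Maurer--Cartan form is built in Sections \ref{sec:trees} and \ref{sec:loops}. Theorems D and A* are proved in Section \ref{sec:comparison}, and the remaining results in Section \ref{sec:final}. The appendix contains a combinatorial vanishing lemma.

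\section{Spaces of Manifolds}\label{sec:spaces}

\subsection{Stabilization}
Write $M=X\times[-1,1]\times[0,1]$, and let $\rho$ be the reflection in the middle coordinate $t$. Fix $r\geq2$ and let $J=\{1,\dots,r\}\times\N$. For each $j\in J$ attach a $(d-2)$-cube $c_j$ to $X$ along one face, using pairwise disjoint discs in $\partial X$. Put
$$W_j=(c_j\times[-1,1]\times[0,1])\,\#\,(S^n\times S^n).$$
Extend $\rho$ over $W_j$ by a reflection of one factor $S^n$. Equivariantly, $W_j$ is the plumbing of neighbourhoods of two round $n$-spheres in $\R^d$ which meet transversally at the origin and are symmetric about a hyperplane. This immerses $W_j$ in $\R^d$. We use the resulting framing to extend the identity $\theta$-structure of $M$ equivariantly over $W_j$.

For finite $F\subset J$ let $X_F=X\cup\bigcup_{j\in F}c_j$ and $M_F=M\cup\bigcup_{j\in F}W_j$. Let $\partial_1M_F=X_F\times[-1,1]\times\{1\}$, and let $\partial_0M_F$ be the closure of the rest of the boundary. Both parts map to $M$ by homotopy equivalences. The manifold $M_F$ is a collar of $\partial_0M_F$ with $2|F|$ handles of index $n$ attached.

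\begin{defn}
For finite $F$, let $\cN_F$ be the moduli space of compact $\theta$-manifolds $N$ with boundary $\partial M_F$ whose structure map $N\to M$ is $n$-connected. It is based at $M_F$. Gluing on the $W_j$ makes it a functor of $F$, and for infinite $F$ we take the homotopy colimit over finite subsets. For $S\subset\{1,\dots,r\}$ put $J_S=S\times\N$, and let $\cM_S$ be the base component of $\cN_{J_S}$.
\end{defn}

Thus $\cM_\emptyset=\BDiff^\theta_\partial(M)$. The involution $\rho$ acts on all of these spaces.

Let $N\in\cN_F$. By Poincar\'e duality, $H_*(N,\partial_0N;\Z[\pi])$ is concentrated in degree $n$, where it is the projective module $\pi_nN$. It has a unimodular intersection form $\lambda$. The $\theta$-structure selects a framed immersion in each homotopy class, and so determines a quadratic refinement $\mu$ \cite[Chapter 5]{Wall}. For $N=M_F$ we get the hyperbolic form, with basis $a_j,b_j$ for $j\in F$. Let $U(F)$ be its isometry group, a colimit if $F$ is infinite, and let $E(F)$ be the commutator subgroup. We write $H$ for the local system $N\mapsto\pi_nN\otimes\Q$, and $H_S$ for its stabilization on $\cM_S$. Tensor powers of $H$ are taken over $\Q$.

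\begin{proposition}\label{prop:cube}
For fixed $k\ge2$ and large $r$, the map $\cM_\emptyset\to\holim_{S\neq\emptyset}\cM_S$ is an isomorphism on $\pi_k$.
\end{proposition}
\begin{proof}
Choose finite sets $F_s\subset J_{\{s\}}$ with union $F$, and put $Q_s=\bigsqcup_{j\in F_s}W_j$. By isotopy extension, the fibres of the cube $S\mapsto\cN_{F\cap J_S}$ over $M_F$ form the cube of spaces of $\theta$-embeddings of $\bigsqcup_{s\notin S}Q_s$ in $M_F$, fixed on the part lying in $\partial M_F$. The spaces of $\theta$-structures form a cartesian cube. Each $Q_s$ has relative handle dimension $n\le d-3$, so the cube of embedding spaces is $(3-d+r(d-n-2))$-cartesian by \cite[Theorem B]{GK}. This bound is independent of $F$ and tends to infinity with $r$. Now pass to the colimit.
\end{proof}

\subsection{Twisted homology}
We have $H^i(N,\partial N;H)\cong H_{d-i}(N;H)$. This group is zero for $i\ne n,d$, and for $i=n$ it is $H\otimes_\pi H\cong\Hom_\pi(H,H)$. The identity therefore extends uniquely to a class $\varepsilon$ on the universal bundle over $\cN_F$, relative to the boundary. For a finite set $A$, the fibre integral $\int\varepsilon^{A}$ is a class of degree $n|A|-d$ with coefficients in $(H^{\otimes A})_\pi$. Using $\lambda$, it defines a $\pi^A$-linear map
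$$\textstyle\int\varepsilon^A:H_{n|A|-d}(\cM_S;H_S^{\otimes A})\longrightarrow\Q[\pi^A/\pi],$$
where $\pi\subset\pi^A$ is the diagonal. For $|A|=2$ this map is $\pm\lambda$.

\begin{proposition}\label{prop:twisted}
Let $S\neq\emptyset$ and let $I$ be a finite set. Products of the classes $\int\varepsilon^A$ give isomorphisms of $\pi^I$-modules
$$H_{n|I|-pd}(\cM_S;H_S^{\otimes I})\cong\bigoplus_{\{A_1,\dots,A_p\}}\ \bigotimes_{i=1}^p\Q[\pi^{A_i}/\pi].$$
The sum is over the partitions of $I$ into $p$ parts, each of size at least two. The homology in other degrees is zero; in particular $\cM_S$ is rationally acyclic. The group $H_1(\cM_S;\Z)$ is finite, and the same isomorphisms hold for every connected abelian cover of $\cM_S$.
\end{proposition}
\begin{proof}
We use the following theorem \cite[Theorem 1.5]{GRW17}. For any $\theta':B\to BO(2n)$ with $B$ connected, take the moduli space of $\theta'$-manifolds with given non-empty boundary and $n$-connected structure map, and stabilize it by standardly framed copies of $S^n\times S^n$. If it is non-empty, its scanning map to $\Omega^\infty\MT\theta'$ is acyclic.

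Let $B\to M$ be the fibration with a section and with fibre $K(\Z[\pi]^I,n+1)$, and let $\theta'$ be its composite with $\theta$. The space of lifts of $N\to M$ to $B$, relative to the boundary, has homotopy groups $H^{n+1-i}(N,\partial N;\Z[\pi]^I)$. It is therefore a $K((\pi_nN)^I,1)$, and there is a spectral sequence
$$H_*\big(\cM_S;\Lambda^*(H_S^{\oplus I})\big)\Longrightarrow H_*(\Omega_0^\infty\MT\theta')=\Sym\big(H_{>0}(\MT\theta')\big).$$
Multiplying the summands of $\Z[\pi]^I$ by positive integers decomposes it into weights. In weight $(1,\dots,1)$ there is a single row, with coefficients $H_S^{\otimes I}$.

By the Thom isomorphism, $H_*(\MT\theta')=H_{*+d}(\pi;\Sym(\Q[\pi]^I[n+1]))$. The part of weight zero has no positive degrees. For $\emptyset\ne A\subset I$, the part of weight one on $A$ and zero elsewhere is $\Q[\pi^A/\pi]$ in degree $(n+1)|A|-d$. This degree is positive exactly when $|A|\geq2$. The projection to this part is the fibre integral of a product of the tautological classes on $B$, which gives $\int\varepsilon^A$. This proves the formula. Finally, $\pi_1\MT\theta$ is finite, acyclic maps pull back to acyclic maps, and connected finite covers of $\Omega_0^\infty\MT\theta'$ have the same rational homology as the base.
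\end{proof}

\subsection{Self-embeddings}
Let $F$ be finite. Let $\cE_F$ be the monoid of $\theta$-embeddings $M_F\to M_F$ which fix $\partial_0M_F$ and are homotopy equivalences. Let $\cS\subset\cN_\emptyset$ consist of the manifolds whose structure map is a homotopy equivalence. Stacking in the two directions of $D^2$ makes $\cS$ a homotopy commutative monoid. It is group-like because $h$-cobordisms are invertible.

The monoid $\cS$ acts on $\cN_F$ by gluing along $\partial_1M_F$, and the complement of an element of $\cE_F$ is an element of $\cS$. Isotopy extension gives the Weiss fibre sequence
\begin{equation}\label{eq:weiss}
\cE_F\longrightarrow\cS\longrightarrow\cN_F,
\end{equation}
whose first map is multiplicative; compare \cite{We21,Ku,BRW}. The group $\pi_1\cN_F$ acts on its long exact sequence. The action on $\pi_*\cE_F$ is by conjugation, and the action on $\pi_*\cS$ is trivial. Since $\cS$ acts on $\cN_F$, the image of $\pi_1\cS$ acts trivially on all homotopy groups of $\cN_F$.

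\begin{lemma}\label{lem:pi0}
The map $\pi_0\cE_F\to U(F)$ is onto, and its kernel is an abelian torsion group. Every element of $E(F)$ is the monodromy of a loop in $\cN_F$.
\end{lemma}
\begin{proof}
The space of maps $M_F\to M$ relative to $\partial_0M_F$ is contractible. By immersion theory, $\theta$-immersions $M_F\to M_F$ relative to $\partial_0M_F$ are thus equivalent to maps, and are classified by endomorphisms of $\pi_nM_F$. If the endomorphism preserves $\lambda$ and $\mu$, the Whitney trick makes the cores of the handles disjoint and embedded. This proves surjectivity.

An element of the kernel is the end of a regular homotopy which starts at the identity. As $n\geq4$, such a regular homotopy of the cores is determined by the normal bordism class of its closed $1$-manifold of double points \cite{Da,HQ}. The bordism group is that of the $\Z/2$-homotopy orbits of a disjoint union of copies of $\Omega M_F$. It is a torsion group in degree one, since $\pi_2M_F=0$. The invariant adds under concatenation. It is unchanged by composition with an embedding which is regularly homotopic to the identity. So the kernel is a subquotient of this bordism group.

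Finally, $\pi_0\cS$ is abelian, so commutators in $\pi_0\cE_F$ lift to $\pi_1\cN_F$ by \eqref{eq:weiss}.
\end{proof}

\begin{lemma}\label{lem:nilpotent}
Let $G\subset\pi_1\cN_F$ preserve a filtration of $H$ of length at most three by $\Q[\pi]$-summands, and act trivially on its quotients. Then $G$ acts nilpotently on $\pi_k\cN_F\otimes\Q$ for $k\geq2$. The class of nilpotence is bounded independently of $F$.
\end{lemma}
\begin{proof}
By \eqref{eq:weiss} it suffices to treat $\pi_k\cE_F\otimes\Q$ for $k\geq1$. Put $N=M_F$. We use the embedding calculus tower \cite{We99,GW} as in \cite{KRW20b}. It is equivariant for conjugation, and it converges at a rate which depends only on $n$. Its first stage is the space of self-maps of $N$ relative to $\partial_0N$, with homotopy groups $\Hom_\pi(\pi_nN,\pi_{n+k}N)$. The $m$th layer, for $m\geq2$, is a space of sections. Its rational homotopy is computed by a Federer spectral sequence from the $\Sigma_m$-invariants of the groups
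$$H^a(N^m,\Delta;V_b),\qquad a\leq mn.$$
Here $\Delta$ consists of the tuples having a repeated point or a point in $\partial_0N$. The $\pi^m$-module $V_b$ is the $b$th rational homotopy group of the total fibre of the cube of configuration spaces $I\mapsto\Emb(I,N)$, for $I\subset\{1,\dots,m\}$.

The universal cover of the complement of finitely many points in $N$ is a wedge of spheres. Its reduced homology consists of $H$ and of the spheres around the punctures, so $G$ acts nilpotently on it. Hence $G$ acts nilpotently on each of its rational homotopy groups, which form a free Lie algebra. This deals with the first stage and, by the Fadell--Neuwirth fibrations, with $V_b$. Filtering $(N^m,\partial_0)$ by diagonals builds $H^*(N^m,\Delta;V_b)$ from finitely many groups $H^*((N,\partial_0N)^{m'};V_b)=\Hom_{\pi^{m'}}(H^{\otimes m'},V_b)$. The action on these is nilpotent as well. All bounds depend only on $n$ and $k$.
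\end{proof}

\subsection{Torelli spaces}\label{sub:torelli}
Let $S\neq\emptyset$, and put $F=J_S$ and $E=E(F)$. If $\lambda$ and $\mu$ vanish on the span of $x$ and $y$, write $t(x,y)$ for the associated Eichler transformation. By the unitary Whitehead lemma, $E$ is perfect and is generated by those $t(x,y)$ for which $x$ and $y$ are multiples of basis vectors \cite[Chapter 5]{HO}.

Split $F=F'\sqcup F''$ into two infinite sets, and let $L$ be the span of the $a_j$ with $j\in F''$. Let $\Xi\subset U(F)$ be the group of isometries which induce the identity on $L$ and on $L^\perp/L$. It is generated by the $t(a,a_j)$ and $t(a,b_j)$ with $a\in L$ and $j\in F'$. The subgroup fixing $L^\perp$ is generated by the commutators $[t(a,a_j),t(a',b_j)]=t(a,a')^{\pm1}$. Thus $\Xi\subset E$ is normalized by $E(F')$, and
\begin{equation}\label{eq:xi}
\Xi^{\mathrm{ab}}\cong L\otimes_{\Z[\pi]}(L^\perp/L).
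\end{equation}

\begin{defn}
A $\Q[E]$-module is \emph{tame} if $\Xi$ acts nilpotently on it, and each of its elements is fixed by $E(F\setminus K)$ for some finite $K$.
\end{defn}

Submodules and quotients of tame modules are tame. Let $\cT_S\to\cM_S$ be the cover defined by the kernel of the monodromy. Let $\widehat\cT_S\to\cT_S$ be the cover defined by the image of $\pi_1\cS$. The space $\widehat\cT_S$ is simple.

\begin{proposition}\label{prop:tame}
The map $\widehat\cT_S\to\cT_S$ is a rational homology isomorphism, and each $H_q(\cT_S)$ is a tame $E$-module.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:pi0}, the monodromy group contains $E$, and the deck group of $\widehat\cT_S\to\cT_S$ is an abelian torsion group. Let $G\subset\pi_1\cM_S$ be the preimage of $\Xi$. It acts nilpotently on each rational homotopy group of $\widehat\cT_S$ by Lemma \ref{lem:nilpotent}. By the Postnikov tower it acts nilpotently on each $H_q(\widehat\cT_S)$. An element of finite order which acts unipotently on a rational vector space acts trivially. This proves the first statement, and the nilpotence of the action of $\Xi$.

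A class in $H_q(\cT_S)$ is carried by a family of manifolds in $\cN_K$, for some finite $K$. Let $K'$ be finite and disjoint from $K$. Then $M_{K'}$ can be isotoped into the union of the $W_j$ with $j\in K'$ and the fixed boundary collar of this family. By Lemma \ref{lem:pi0}, each $u\in E(K')$ is realized by a loop supported there. This loop is a homotopy from the family to its translate by $u$.
\end{proof}

\section{Graph Lie Algebras}\label{sec:graphs}

\subsection{Graphs with hairs}
We now allow graphs to have \emph{hairs}, that is, half-edges which belong to no edge. Hairs count towards valence but not towards $e$. If $\Gamma$ has hair set $I$, then $\pi^v$ acts on $H^{\otimes I}$ through the vertices carrying the hairs. Put $H$ in degree $n$, use the Koszul sign rule, and define
$$\cG(H)=\bigoplus_{[\Gamma]}\Big(\det\Gamma\otimes C_*\big(\pi^v;\Q[\Lab(\Gamma)]\otimes H^{\otimes I}\big)\Big)_{\mathrm{Aut}\,\Gamma}.$$
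Thus $\cG(0)=\GC_d(\pi)$. Two hairs labelled $x$ and $y$ can be glued to form a new first edge, labelled by $\lambda(x,y)\in\Q[\pi]$. Let $\Delta$ be the sum over all such gluings within one graph. Let $[-,-]$ be the shuffle product followed by the sum over all gluings between two graphs. Since edges are odd, the operator $\partial+\delta+\Delta+[-,-]$ on $\Sym\cG(H)$ has square zero. It makes $\Sym\cG(H)$ the Chevalley--Eilenberg complex of a differential graded Lie algebra $\cG(H)[-1]$.

The \emph{loop order} of $\Gamma$ is $\ell=e-v+1$, and we write $\cG=\bigoplus\cG_\ell$. The operator $\Delta$ raises $\ell$ by one, while $\partial$, $\delta$ and the bracket preserve it. The \emph{weight} of $\Gamma$ is $w=|I|+2\ell-2\geq1$, and all operations preserve total weight. A graph of weight $w$ contributes in degrees at least
\begin{equation}\label{eq:conn}
(\ell-1)d-e+n|I|=nw-e\geq(n-\tfrac32)w\geq\tfrac52w.
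\end{equation}
The reflection changes the sign of $\lambda$. It therefore acts on the Lie algebra by $(-1)^{e+v}\rho_*$, where $\rho_*$ is applied to the labels of the hairs.

If $I\neq\emptyset$, the coefficient module is free over $\pi^v$, so the bar complex projects quasi-isomorphically to the coinvariants. These are
\begin{equation}\label{eq:small}
B_\Gamma\otimes_{\pi^I}H^{\otimes I},\qquad B_\Gamma=\Q\big[(\Lab(\Gamma)\times\pi^I)/\pi^v\big].
\end{equation}
We call this the \emph{small model}. The projection commutes with splitting and gluing.

\subsection{Maurer--Cartan forms}
Write $\Omega(Y;V)$ for the polynomial forms on a simplicial set $Y$ with coefficients in a local system $V$. A \emph{Maurer--Cartan form} is an element $\varphi\in\Omega(Y;\cG(H))$ of total degree zero with
\begin{equation}\label{eq:MC}
(\dd+\partial+\delta+\Delta)\varphi+\tfrac12[\varphi,\varphi]=0.
\end{equation}
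The Maurer--Cartan forms on simplices make up a simplicial set $\MC(H)$. We recall the standard facts about it \cite{Qu,Ge}, which apply by \eqref{eq:conn}. It is simply connected and rational, with homotopy groups $H_*(\cG(H))$. It is the limit of a tower of principal fibrations, whose $w$th fibre is the generalized Eilenberg--Mac Lane space of the weight $w$ part of $\cG(H)$. Integrating the exponential of the universal form gives a natural quasi-isomorphism $C_*(\MC(H))\to\Sym\cG(H)$.

For $S\subset\{1,\dots,r\}$ let
$$Z_S=E(\Z/2)\times\hocolim_{\emptyset\neq T\subset S}\cM_T,\qquad Z=Z_{\{1,\dots,r\}},$$
regarded as simplicial sets. Then $\rho$ acts freely on $Z$, we have $Z_S\cap Z_{S'}=Z_{S\cap S'}$, and $Z_S\simeq\cM_S$ if $S\neq\emptyset$. Let $H_J$ denote the local system on $Z$. On $Z_S$ it is the orthogonal sum of $H_S$ and the constant systems $H_{\{s\}}$ with $s\notin S$. Define
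$$\fg_\ell=\{\psi\in\Omega(Z;\cG_\ell(H_J))\ :\ \psi|_{Z_S}\text{ has values in }\cG_\ell(H_S)\text{ for every }S\}.$$
We give this the cohomological total degree. The next two sections construct a Maurer--Cartan form $\varphi=\sum_\ell\varphi_\ell$ with $\varphi_\ell\in\fg_\ell$.

\section{Trees}\label{sec:trees}

\subsection{Derivations}
Suppose for the moment that $H$ is finitely generated. Let $\LL=\prod_m\LL^m$ be the free graded Lie algebra on $H[n-1]$, completed by word length. Let $\omega\in\LL^2_\pi$ be the element dual to $\lambda$; its sign is fixed below. The Lie algebra of $\pi$-equivariant derivations which raise word length is $\Der^+=\Hom_\pi(H,\LL^{\geq2})\cong H\otimes_\pi\LL^{\geq2}$. Evaluation at $\omega$ corresponds to the bracket, so there is an exact sequence
\begin{equation}\label{eq:der}
0\longrightarrow\Der^+_\omega\longrightarrow\Der^+\longrightarrow\LL^{\geq3}_\pi\longrightarrow0.
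\end{equation}
The homology of the complex of trees under $\delta$ is the cyclic Lie operad, and cyclic Lie words form the kernel of the bracket $H\otimes\LL\to\LL$ \cite{Ko}. Combined with the small model, this gives a map of Lie algebras $\cG_0(H)[-1]\to\Der_\omega^+$. It is a surjective quasi-isomorphism in each weight, and it is compatible with stabilization.

\subsection{Normalized connections}
Each simplex $\sigma$ of $Z$ comes with a finite set $F\subset J$ and a bundle $N_\sigma\to\Delta^k$ of manifolds in $\cN_F$. The bundle over a face is a stabilization of the bundle belonging to that face. We model these bundles compatibly by simplicial sets, so that $\partial_1N_\sigma=\Delta^k\times X_F\times\Delta^1$ for a fixed triangulation of $X_F$.

For a $\pi$-module $V$, let $\cA(\sigma;V)$ consist of the forms on $N_\sigma$ with coefficients in $V$ which vanish on $\partial_0N_\sigma$ and restrict on $\partial_1N_\sigma$ to $\dd t\wedge\beta$, with $\beta$ a form on $\Delta^k\times X_F$. These conditions are preserved by products. The inclusion of $\cA(\sigma;V)$ into the forms relative to $\partial_0N_\sigma$ is a quasi-isomorphism, by the suspension isomorphism for $(X_F,\partial X_F)$. Its cohomology is therefore $\Hom_\pi(H,V)$, in degree $n$.

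\begin{defn}
A \emph{connection} over $\sigma$ is a pair $D\in\Omega(\Delta^k;\Der^+)$ and $\alpha=\sum_m\alpha_m\in\cA(\sigma;\LL)$, both of cohomological degree one, with
$$(\dd+D)^2=0,\qquad(\dd+D)\alpha+\tfrac12[\alpha,\alpha]=0.$$
We require that $\alpha_1$ vanish on the whole fibrewise boundary and represent $\varepsilon$. The connection is \emph{normalized} if the form $\eta=\int_{X_F}\beta\in\Omega(\Delta^k;\LL_\pi)$ equals $\omega$.
\end{defn}

For any connection, $[\alpha,\alpha]$ vanishes on the boundary, so $(\dd+D)\eta=0$. We have $\eta_1=0$. By Stokes' theorem, $\eta_2=\pm\frac12\int[\alpha_1,\alpha_1]$, which is $\pm\omega$. We choose the sign of $\omega$ so that $\eta_2=\omega$. For a normalized connection, $D$ thus has values in $\Der^+_\omega$.

On $W_j$ there is a normalized connection with $D=0$ and $\alpha=\alpha_1+\alpha_2$. Indeed, $[\alpha_1,\alpha_1]$ is exact relative to the complement of the top face, and longer brackets vanish for reasons of dimension. After averaging it is $\rho$-invariant. We stabilize a connection by gluing it to these standard ones. This is possible because all forms vanish on the discs along which we glue.

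\begin{lemma}\label{lem:extend}
A normalized connection over $\partial\sigma$ extends to a normalized connection over $\sigma$.
\end{lemma}
\begin{proof}
The form $\alpha_1$ extends, since $H^i(N,\partial N;H)=0$ for $i<n$ and its class in degree $n$ is prescribed. Let $D_m$ be the part of $D$ which maps $H$ to $\LL^m$. Suppose that both equations hold in word lengths less than $m$, and extend $D_m$ and $\alpha_m$ arbitrarily. By the Bianchi identity, the two errors in length $m$ form a cocycle in the mapping cone of
$$\Omega(\Delta^k;\Hom_\pi(H,\LL^m))\longrightarrow\cA(\sigma;\LL^m),\qquad G\mapsto G(\alpha_1).$$
This cocycle vanishes over $\partial\sigma$. The map is a quasi-isomorphism over every simplex, hence also relative to $\partial\sigma$. So the errors can be removed, and by induction we get a connection.

Now $\eta-\omega$ has word length at least three and vanishes over $\partial\sigma$. By \eqref{eq:der} and induction on length, there is a degree zero element $g\in\exp\Omega(\Delta^k;\Der^+)$, trivial over $\partial\sigma$, with $g\eta=\omega$. Replace $\dd+D$ by $g(\dd+D)g^{-1}$ and $\alpha$ by $g\alpha$.
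\end{proof}

\begin{proposition}\label{prop:trees}
There is a $\rho$-invariant $\varphi_0\in\fg_0$ of degree zero with $(\dd+\partial+\delta)\varphi_0+\frac12[\varphi_0,\varphi_0]=0$. For $|A|\ge3$, let $\kappa_A$ be the class on $Z_S$ of its coefficient at the one-vertex tree with hair set $A$, in the small model. Then $\kappa_A$ acts on twisted homology as a non-zero multiple of $\int\varepsilon^A$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:extend} to one simplex in each $\rho$-orbit, by induction over the skeleta of $Z$. We obtain an invariant Maurer--Cartan form $D$ with values in $\Der^+_\omega$, which over $Z_S$ involves only $H_S$. The map from $\fg_0$ to the complex of such forms is a surjective quasi-isomorphism in each weight, as one sees by filtering by skeleta. So $D$ lifts to $\varphi_0$, by induction on the weight and averaging over $\rho$.

Write $\circ$ for the contraction of two slots $i,i'$ by $\lambda$. The Maurer--Cartan equation for trees with one edge reads
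\begin{equation}\label{eq:kappa}
\kappa_{A\sqcup i}\circ\kappa_{i'\sqcup A'}=-\kappa_{A\sqcup A'}.
\end{equation}
On the other hand, $\dd\alpha_2+D_2(\alpha_1)+\frac12[\alpha_1,\alpha_1]=0$. Multiply this equation by $\alpha_1^{m}$, which vanishes on the boundary, and integrate along the fibres. For $m=1$ we find that the class of $D_2$, and hence $\kappa_A$ with $|A|=3$, is a non-zero multiple of $\int\varepsilon^3$. For general $m$ we find that $\int\varepsilon^{m+2}$ is a non-zero multiple of $\int\varepsilon^{m+1}\circ\int\varepsilon^3$. The statement follows from \eqref{eq:kappa} by induction.
\end{proof}

For $|A|=2$ we let $\kappa_A$ be $\pm\lambda$, with the sign for which \eqref{eq:kappa} continues to hold. Proposition \ref{prop:twisted} remains true with the $\kappa_A$ in place of the $\int\varepsilon^A$.

\section{Graphs with Loops}\label{sec:loops}

We shall often use the following fact. If a complex has a complete decreasing filtration whose graded pieces have no cohomology in degree $i$, then the complex has none either.

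\subsection{Support at infinity}
Proposition \ref{prop:twisted} computes cohomology with coefficients in modules $\Hom_{\pi^I}(H^{\otimes I},V)$. As $H=H_S$ has infinite rank, our coefficients $V\otimes_{\pi^I}H^{\otimes I}$ are smaller. We next compare the two.

Enumerate the basis of $H$ by $\N$. Then $\Hom_{\pi^I}(H^{\otimes I},V)$ is the space of all functions $\N^I\to V$, and $\lambda$ identifies $V\otimes_{\pi^I}H^{\otimes I}$ with the finitely supported ones. Let $G^m$ consist of the functions which have finite support in any $m$ or fewer variables, whenever the others are fixed. Thus $G^0$ contains all functions, and $G^m$ is the space of finitely supported functions for $m\geq|I|$. Let $\Phi_m(V)$ be $G^{m-1}/G^m$ in the case $|I|=m$. This is an exact functor of the vector space $V$.

\begin{lemma}\label{lem:infinity}
For $m\geq1$ there is a $U(J_S)$-equivariant isomorphism
$$G^{m-1}/G^m\cong\bigoplus_{I'\subset I,\ |I'|=m}\Hom_{\pi^{I\setminus I'}}\big(H^{\otimes I\setminus I'},\Phi_m(V)\big),$$
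where $U(J_S)$ acts trivially on $\Phi_m(V)$.
\end{lemma}
\begin{proof}
The map fixes the variables outside $I'$ and takes the class of the resulting function. Its kernel is $G^m$. An element of $U(J_S)$ involves finitely many basis vectors. It therefore changes a function of $m$ variables lying in $G^{m-1}$ at only finitely many places, which proves equivariance.

For surjectivity, fix $I'$ and an element of $\Phi_m(V)$ for each $x\in\N^{I\setminus I'}$. Represent it by a function $f_x$ supported where all variables exceed all entries of $x$, and put $f(x,y)=f_x(y)$. If one of the variables in $I'$ is fixed, then only finitely many $x$ contribute, and $f$ has finite support in all other variables. So $f\in G^{m-1}$ has the given image in the summand of $I'$, and zero image in the others.
\end{proof}

\subsection{The obstruction groups}
Let $S\neq\emptyset$. On $Z_S$, let $\cG_\ell^{(j_0)}\subset\cG_\ell(H_J)$ be the summand in which exactly $j_0$ hairs are labelled by the constant system $H_S^\perp$. It is preserved by the twisted differential
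$$\dd_0=\dd+\partial+\delta+[\varphi_0,-].$$

\begin{lemma}\label{lem:vanishing}
For $\ell\geq1$, the $\rho$-invariant cohomology of $\big(\Omega(Z_S;\cG_\ell^{(j_0)}),\dd_0\big)$ vanishes in degrees at least $-j_0$.
\end{lemma}
\begin{proof}
Graphs without hairs form a summand. Since $Z_S$ is rationally acyclic, its cohomology lies in degrees at most $3-d$. For the other graphs we use the small model \eqref{eq:small}. The operator $[\varphi_0,-]$ grafts trees onto the hairs labelled by $H=H_S$. We call these hairs \emph{active}, and the other $j_0$ hairs \emph{passive}.

\textbf{Step 1: Completion.} Replace the coefficients of each graph by the larger module $G^0$. Over any simplex, $\varphi_0$ involves finitely many basis vectors. Hence $\dd_0$ extends to the completed complex and preserves the filtration $G^m$. On $G^{m-1}/G^m$ it grafts no trees onto the hairs in $I'$, so these hairs become passive. By Lemma \ref{lem:infinity}, it now suffices to bound the cohomology of complexes of the form
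\begin{equation}\label{eq:completed}
\prod_{[\Gamma]}\Big(\det\Gamma\otimes\Omega\big(Z_S;\Hom_{\pi^I}(H^{\otimes I},\Phi B_\Gamma)\big)\Big)_{\mathrm{Aut}\,\Gamma},
\end{equation}
up to taking invariants of permutations of the passive hairs. Here $\Gamma$ has active hair set $I$ and $j=j_0+m$ numbered passive hairs, $\Phi$ is an exact functor of vector spaces, and every hair has homological degree $n$. The case $m=0$ is the completed complex itself. The cases $m\geq1$ filter the quotient by the original complex, so their contribution to the latter is one degree higher.

\textbf{Step 2: Passing to twisted homology.} Let $\cC(I)$ be the complex of currents on $Z_S$ with coefficients in $H^{\otimes I}$, that is, the coend of $\Omega(\Delta^\sigma;\Q)^\vee\otimes H^{\otimes I}$ over the simplices $\sigma$. Shift it down by $n|I|$. It consists of free $\pi^I$-modules. By induction over skeleta, it computes twisted homology, and the map from the forms in \eqref{eq:completed} to $\Hom_{\pi^I}(\cC(I),\Phi B_\Gamma)$ is a quasi-isomorphism. The homology of $\cC(I)$ lies in the degrees $-pd$ by Proposition \ref{prop:twisted}.

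Grafting a tree onto a hair $i$ gives a graph $\Gamma'$ with active hair set $I^+=(I\setminus i)\sqcup A'$. We have $B_{\Gamma'}=\Ind B_\Gamma$, where we induce along the diagonal $\pi^I\to\pi^{I^+}$. The corresponding term of $\dd_0$ is induced by the cap product with the coefficient of this tree in $\varphi_0$. That is a map $\cC(I^+)\to\Ind\cC(I)$, whose degree is the number of edges of the tree. In degree zero it is a chain map. All of these maps therefore preserve the truncations $\tau_{\geq q}\cC(I)$.

The truncations need not be projective, so we resolve them. Since $\pi$ is torsion-free, it acts freely on the set of its non-empty finite subsets, which is a commutative semigroup under union. The chains on the contractible groupoid with these objects form a free resolution $P\to\Q$ with an equivariant, associative and commutative product. Replace $\cC(I)$ by $P^{\otimes I}\otimes\cC(I)$. The grafting maps extend, using the product $P^{\otimes A'}\to P$.

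The truncations now give a complete filtration of \eqref{eq:completed}. Up to quasi-isomorphism, its graded pieces are obtained by replacing $\cC(I)$ with $H_{-pd}\cC(I)$, for $p\geq0$. On these pieces only the trees without edges act, and they do so by \eqref{eq:kappa}. The module $H_{-pd}\cC(I)$ is a sum of modules $\Ind_{\pi^p}^{\pi^I}\Q$. Regard the $p$ parts of a partition as $p$ colours. Using the multiplication $P^{\otimes I}\to P^{\otimes p}$, we find that the $p$th piece is quasi-isomorphic to the $\Sigma_p$-invariants of
$$\Hom_{\pi^p}\big(P^{\otimes p},\cD(\ell,j,p)\big).$$
Here $\cD(\ell,j,p)$ is the complex of coloured graphs defined in Appendix \ref{app}, graded by the number of edges $e$.

\textbf{Step 3: Counting degrees.} Suppose first that $(\ell,j,p)=(1,0,1)$. The reflection changes the sign of each fibre integral, and $(-1)^{e+v}=1$. So $\rho$ acts by $-1$ on this piece, and there are no invariants.

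In all other cases, Proposition \ref{prop:colours} shows that the cohomology of $\cD(\ell,j,p)$ lies in $e\leq3(\ell-1)+j+2p$. The group $\pi^p$ has cohomological dimension at most $p(d-3)$. A class with $e$ edges and with group cohomology degree $a$ has total degree
$$e+a-(\ell-1+p)d-jn\ \leq\ -(\ell-1)(d-3)-p-j(n-1).$$
Adding $j_0$ and the shift from Step 1 adds at most $j$. The result is at most $-(\ell-1)(d-3)-p-j(n-2)$. This is negative, since there is no graph with $\ell=1$ and $p=j=0$.
\end{proof}

\begin{theorem}\label{thm:MC}
The form $\varphi_0$ extends to a Maurer--Cartan form $\varphi=\sum_\ell\varphi_\ell$ with $\varphi_\ell\in\fg_\ell$.
\end{theorem}
\begin{proof}
In loop order $\ell\geq1$, equation \eqref{eq:MC} reads
$$\dd_0\varphi_\ell=-\Delta\varphi_{\ell-1}-\tfrac12\sum_{0<i<\ell}[\varphi_i,\varphi_{\ell-i}].$$
If the earlier terms are $\rho$-invariant solutions, the right side is an invariant cocycle of degree one. It suffices to show that $H^1(\fg_\ell,\dd_0)^\rho=0$.

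For $R\subset\{1,\dots,r\}$ with complement $R^c$, let $\cG_\ell^R$ be the summand of $\cG_\ell(H_J)$ over $Z_{R^c}$ in which each of the constant systems $H_{\{s\}}$, $s\in R$, labels at least one hair. Restriction and projection give a sequence of complexes
$$0\to\fg_\ell\to\Omega(Z;\cG_\ell(H_J))\to\bigoplus_{|R|=1}\Omega(Z_{R^c};\cG^R_\ell)\to\bigoplus_{|R|=2}\Omega(Z_{R^c};\cG^R_\ell)\to\cdots.$$
This sequence is exact. To see this, filter by skeleta and take a simplex, with $T$ minimal such that it lies in $Z_T$. The graphs whose labels involve exactly the indices $R_0\subset T^c$ outside $T$ contribute the alternating complex of subsets of $R_0$. That complex is exact unless $R_0=\emptyset$, and the remaining graphs are those allowed in $\fg_\ell$.

A graph in $\cG_\ell^R$ has $j_0\geq|R|$. By Lemma \ref{lem:vanishing}, the term indexed by $R$ has no invariant cohomology in degree $1-|R|$. The theorem follows.
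\end{proof}

\section{Comparison with the Unitary Group}\label{sec:comparison}

Let $S\neq\emptyset$, and write $F=J_S$, $H=H_S$, $U=U(F)$ and $E=E(F)$.

\subsection{Two algebraic results}
Applying $\lambda$ to the pairs of a perfect matching of $I$ defines a map to a trivial $U$-module,
$$H^{\otimes I}\longrightarrow\mathrm{Mat}(I):=\bigoplus_{\text{perfect matchings}}\ \bigotimes_{\text{pairs}}\Q[\pi].$$

\begin{proposition}\label{prop:djament}
This map is onto, and its kernel $V$ satisfies $H_*(E;V)=0$.
\end{proposition}
\begin{proof}
Let $\mathfrak q$ be the contravariant functor of $(-1)^n$-quadratic forms on finitely generated free $\Z[\pi]$-modules. The main theorem of \cite{Dj} holds over any ring with involution. For a polynomial functor $\Psi$ from such modules to rational vector spaces, it gives a natural isomorphism
$$H_*\big(U;\Psi(\Z[\pi]^{2\infty})\big)\cong H_*(U)\otimes\Tor_*(\Q[\mathfrak q],\Psi),$$
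where $\Tor$ is taken in the functor category. We apply it to $\Psi(L)=(L\otimes\Q)^{\otimes I}$.

The chains on the bar construction of $L^{\oplus I}$ form a complex of projective functors $\Q[\Hom(C^\bullet,L)]$. Its homology in weight $(1,\dots,1)$ is $\Psi(L)$, in degree $|I|$. So the $\Tor$ groups, shifted by $|I|$, are the part of this weight in the homology of the connected simplicial abelian group $\mathfrak q(C^\bullet)$. The rational homotopy of that group lies in degree two. Its part of weight one in two given coordinates is $\Q[\pi]$. Hence the $\Tor$ groups are $\mathrm{Mat}(I)$, in degree zero. This proves surjectivity and $H_*(U;V)=0$.

The group $U/E$ acts trivially on $H_*(E;V)$. Indeed, a homology class involves finitely many basis vectors, and each element of $U/E$ has a representative supported away from them. The lowest non-zero group $H_q(E;V)$ would thus equal $H_q(U;V)$, so there is none.
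\end{proof}

The next lemma is in the spirit of the classification of polynomial functors on hermitian spaces by Djament and Vespa \cite{DV}.

\begin{lemma}\label{lem:detect}
If $V$ is a non-zero tame $E$-module, then $(V\otimes H^{\otimes m})_E\neq0$ for some $m\geq0$.
\end{lemma}
\begin{proof}
We use the notation of Section \ref{sub:torelli}. First we show that $E(F')$ fixes $V^\Xi$. Let $w\in V^\Xi$ be fixed by $E(F\setminus K)$, and choose $i\in F''\setminus K$. An element of $E(F''\setminus K)$ takes $a_i$ to $b_i$. So $w$ is fixed by $t(a_i,x)$ and $t(b_i,y)$, whenever $x$ and $y$ are multiples of basis vectors indexed by $F'$. If $\lambda(x,y)=0$, their commutator is $t(x,y)^{\pm1}$. These elements generate $E(F')$.

Choose a bijection $\iota:F\to F'$. For $w\in V$ fixed by $E(F\setminus K)$, let $\iota_*w$ be the image of $w$ under an even finite permutation of $F$ which agrees with $\iota$ on $K$. This is independent of choices. It identifies the $E$-module $V$ with an $E(F')$-submodule $V'\subset V$.

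Let $\mathfrak a$ be the augmentation ideal of $\Q[\Xi]$, and take the largest $m$ with $\mathfrak a^mV'\neq0$. Multiplication gives a non-zero $E(F')$-equivariant map $\mathfrak a^m/\mathfrak a^{m+1}\otimes V'\to V^\Xi$, with trivial action on the target. Now $\mathfrak a^m/\mathfrak a^{m+1}$ is a quotient of $(\Xi^{\mathrm{ab}}\otimes\Q)^{\otimes m}$. By \eqref{eq:xi}, $\Xi^{\mathrm{ab}}\otimes\Q$ is a sum of copies of the standard module of $E(F')$. Transporting back along $\iota$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem D}
Let $\cM'\to\cM_S$ be the finite abelian cover with monodromy group $E$. Its Torelli cover is again $\cT_S$. Let $\mathbf K$ be the rationalization of $BE^+$. This is a simply connected product of rational Eilenberg--Mac Lane spaces, independent of $S$, with $\pi_k\mathbf K=\KU_k(\Z[\pi])\otimes\Q$ for $k\geq2$. Let $B$ be the homotopy fibre of $BE\to\mathbf K$. It is rationally acyclic.

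Since $\cM'$ is rationally acyclic, the map $\cM'\to\mathbf K$ is null-homotopic. We choose a null-homotopy for $S=\{1,\dots,r\}$ and restrict it to the other $S$. Together with $\varphi$ it gives a map
$$f:\cM'\longrightarrow Y:=\big(\MC(H)/\!/E\big)\times_{BE}B$$
over $BE$. On homotopy fibres this is a map $f_S:\cT_S\to\MC(H)\times\Omega\mathbf K$.

\begin{lemma}\label{lem:twistediso}
For every $I$, the map $f$ is an isomorphism on homology with coefficients in $H^{\otimes I}$.
\end{lemma}
\begin{proof}
Let $V$ be as in Proposition \ref{prop:djament}. As $\mathbf K$ is simply connected, the lowest non-zero group $H_q(B;V)$ would equal $H_q(E;V)$. So $H_*(B;V)=0$, and $H_*(B;H^{\otimes I})=\mathrm{Mat}(I)$ lies in degree zero. Each term of $\Sym\cG(H)\otimes H^{\otimes I}$ is a summand of a sum of tensor powers of $H$. Therefore $H_*(Y;H^{\otimes I})$ is the homology of the coinvariants $(\Sym\cG(H)\otimes H^{\otimes I})_E$.

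These coinvariants are spanned by possibly disconnected graphs, together with a perfect matching of the union of their hairs and $I$. Draw a matched pair of hairs as a dashed edge, labelled by $\pi$. The gluing part of the differential makes a dashed edge solid. Filter by the number of vertices, which removes $\delta$. This filtration is finite in each weight.

Fix the graph formed by all edges, solid and dashed. Its contribution is the total complex of a cube, with one direction for each edge. Each map in the cube is an isomorphism or a shuffle map, and so is a quasi-isomorphism. Hence only graphs without edges contribute to the homology. Such a graph, with its matching, is a partition of $I$ into parts $A$ of size at least two, and each part contributes $\Q[\pi^A/\pi]$. Projected to these terms, $f_*$ is the evaluation of the products of the classes $\kappa_A$. This is an isomorphism by Propositions \ref{prop:twisted} and \ref{prop:trees}.
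\end{proof}

\begin{theorem}\label{thm:stable}
For $S\ne\emptyset$, the map $\widehat\cT_S\to\MC(H_S)\times\Omega\mathbf K$ is a rational homotopy equivalence.
\end{theorem}
\begin{proof}
Both spaces are simple. By Proposition \ref{prop:tame} it suffices to show that $f_S$ is a rational homology isomorphism. Suppose that its relative homology vanishes below degree $q$, and let $V$ be the relative homology in degree $q$. Lemma \ref{lem:twistediso} and the relative Serre spectral sequence give $(V\otimes H^{\otimes I})_E=0$ for all $I$. There is an exact sequence
$$0\to\operatorname{coker}H_q(f_S)\to V\to\ker H_{q-1}(f_S)\to0.$$
The homology of the source of $f_S$ is tame by Proposition \ref{prop:tame}. That of the target is tame by \eqref{eq:conn}, since $E$ acts trivially on $H_*(\Omega\mathbf K)$. So both outer terms are tame. Lemma \ref{lem:detect} shows first that the right term is zero, and then that the left term is zero.
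\end{proof}

Theorem D follows by taking homotopy groups.

\subsection{Proof of Theorem A*}
Replace $\widehat\cT_S$ by the equivalent space $\hocolim_{\emptyset\neq T\subset S}\widehat\cT_T$. Since $\varphi_\ell\in\fg_\ell$, the maps of Theorem \ref{thm:stable} are then natural in $S$. We obtain a map
$$\holim_{S\neq\emptyset}\widehat\cT_S\longrightarrow\Omega\mathbf K\times\holim_{S\neq\emptyset}\MC(H_S).$$
Its homotopy fibre is a finite homotopy limit of spaces with torsion homotopy groups. So it is a rational isomorphism on $\pi_k$ for $k\geq2$. Fix such a $k$ and take $r$ large. By Proposition \ref{prop:cube}, $\pi_k$ of the source is $\pi_k\BDiff^\theta_\partial(M)$.

For the target, note that $H_S=\bigoplus_{s\in S}H_{\{s\}}$. A graph of weight $w$ has at most $w+2$ hairs. So the weight $w$ part of the cube $S\mapsto\cG(H_S)$ is cartesian if $w+2<r$. In the other weights its total fibre lies in degrees at least $\frac52(r-2)-r$, by \eqref{eq:conn}. The tower of principal fibrations now shows that the connectivity of $\MC(0)\to\holim_{S\neq\emptyset}\MC(H_S)$ tends to infinity with $r$. As $\pi_k\MC(0)=H_k(\GC_d(\pi))$, the theorem is proved. \qed

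\section{Removing the Tangential Structure}\label{sec:final}

\subsection{Proof of Theorem A}
The space $\Map_\partial(M,M)$ is contractible, because $M$ is aspherical and $\partial M\to M$ is onto on $\pi_1$. So $\Bun_\partial(TM,TM)$ is the loop space of the space of maps $M\to BSO(d)$ which agree with $\theta$ on the boundary. Rationally, $BSO(d)$ is a product of Eilenberg--Mac Lane spaces, by means of $L_1,\dots,L_{n-1}$ and the Euler class. By Poincar\'e duality, $\pi_k\Bun_\partial(TM,TM)\otimes\Q$ is thus the first term in Theorem A. Given Theorem A*, it remains to show that the connecting maps
$$\pi_k\BDiff_\partial(M)\longrightarrow\pi_{k-1}\Bun_\partial(TM,TM)\otimes\Q,\qquad k\geq2,$$
are zero.

Let $N\to S^k$ be an $M$-bundle with trivialized boundary. It is fibre homotopy trivial relative to the boundary. Its image under the connecting map is determined by the differences between its vertical $L$-classes and Euler class and those of the trivial bundle. These are classes $z\in H^*(M,\partial M)\otimes H^k(S^k)$. Glue $N$ to the trivial bundle along the boundary. The result is fibre homotopy equivalent to the product of $S^k$ with the double of $M$.

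By the Novikov conjecture, these two closed manifolds have the same higher signatures. So $\int xz=0$ for all $x\in H^*(\pi)$, if $z$ comes from an $L$-class. The same holds for the Euler class, which is the restriction of the fibrewise diagonal class to the diagonal and is therefore a fibre homotopy invariant. By duality, $z=0$ in each case. \qed

\subsection{Proof of Corollaries B and C}
Rationally, $\KU_k$ is the sum of the Wall group $L_{k+d}$ and the invariants of the duality on $K_k$ \cite{CDH,HS}. The duality acts by $-1$ on $K_k(\Z)\otimes\Q$ for $k>0$ \cite{FH}. So for $k>0$ the group $\KU_k(\Z)\otimes\Q$ is $\Q$ if $4$ divides $k+d$, and is zero otherwise. The Bass--Heller--Swan and Shaneson splittings give
$$\KU_k(\Z[\Z])\otimes\Q\cong(\KU_k(\Z)\oplus\KU_{k-1}(\Z))\otimes\Q.$$
The Novikov conjecture holds for the trivial group and for $\Z$. The orbits of the trivial labellings form a summand of $\GC_d(\Z)$ which is quasi-isomorphic to $\GC_d(1)\otimes C_*(\Z;\Q)$. Theorem A now gives $\pi_k\BDiff_\partial(D^d)\otimes\Q\cong D_k$ and the first formula of Corollary B. The former also holds for $k=1$, where both sides are zero. Each $D_k$ is finite-dimensional.

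Let $M=S^1\times D^{d-1}$ and $Y=\mathrm{Top}(d)/O(d)$. By smoothing theory \cite[Essay V]{KS}, $\Homeo_\partial(M)/\Diff_\partial(M)$ is a union of components of $\Omega^dY\times\Omega^{d-1}Y$, and $\Omega_0^dY\simeq\BDiff_\partial(D^d)$. Its $k$th rational homotopy group is thus $D_k\oplus D_{k-1}$. We claim that this group injects into $\pi_k\BDiff_\partial(M)\otimes\Q$.

The map $\Homeo_\partial(M)\to\Omega^{d-1}Y$ factors through the group of bounded homeomorphisms of $\R\times D^{d-1}$ which fix the boundary. That group is contractible by the Alexander trick. So the kernel lies in $\pi_k\BDiff_\partial(D^d)\otimes\Q$. But this injects, since there are embeddings $D^d\subset M\subset D^d$. This proves the claim and the second formula. Multiplying all labels by $m\ge1$ gives a quasi-isomorphism from the summand of $\GC_d^\times$ of primitive classes to the summand of classes of divisibility $m$. This proves the last statement of Corollary B.

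Since $\Omega^{d-2}SO(2)$ is contractible, a long knot has a contractible space of normal framings. The complement of the unknot is $M$. By isotopy extension, $\pi_k\Emb_\partial(D^{d-2},D^d)$ is therefore the kernel of the split surjection $\pi_k\BDiff_\partial(M)\to\pi_k\BDiff_\partial(D^d)$. Corollary C follows. \qed

\appendix
\section{Coloured Graphs}\label{app}

Fix $\ell\geq1$ and an exact functor $\Phi$ of rational vector spaces. Consider the graphs of loop order $\ell$ which have $j$ numbered passive hairs, and whose other hairs are coloured with $p$ colours, each colour being used at least twice. Let
$$\cD(\ell,j,p)=\prod_{[\Gamma]}(\det\Gamma\otimes\Phi B_\Gamma)_{\mathrm{Aut}\,\Gamma},$$
graded by the number of edges $e$. Recall that $B_\Gamma$ is spanned by the labellings of edges and hairs by $\pi$, modulo $\pi^v$. The group $\pi^p$ acts on the labels of the coloured hairs.

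The differential is $\delta$ plus a sum over the coloured hairs. A hair with label $g$ is replaced by a new first edge, labelled $1$, which ends in a new vertex carrying $-\sum_{m\geq2}g^m/m!$. Here $g^m$ stands for $m$ hairs of the same colour, each labelled $g$. This is relation \eqref{eq:kappa}, written in terms of coinvariants.

\begin{proposition}\label{prop:colours}
If $(\ell,j,p)\neq(1,0,1)$, then $H^e\cD(\ell,j,p)=0$ for $e>3(\ell-1)+j+2p$.
\end{proposition}

We first treat the complex $\cD^+(\ell,j)$ with a single colour, which is used at least once.

\begin{lemma}\label{lem:onecolour}
If $(\ell,j)\neq(1,0)$, then $H^e\cD^+(\ell,j)=0$ for $e>3(\ell-1)$.
\end{lemma}
\begin{proof}
Every graded piece below involves finitely many graphs in each degree. The functor $\Phi$ thus plays no role, and we omit it.

The \emph{core} of a graph is obtained by deleting its coloured hairs, and then repeatedly deleting univalent vertices with their edges. It may have bivalent vertices. The graph consists of its core and a forest with coloured hairs at each vertex of the core. The forests at bivalent vertices are non-empty.

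Say that a core vertex has the \emph{mark} $g$ if its forest is the series $\exp(g)-1$ of bare hairs. Let $\mathcal R$ be spanned by the cores in which some vertices are marked and the others have empty forests. At least one vertex is marked, and so is every bivalent vertex. Then $\mathcal R$ is a subcomplex. Indeed, splitting off a vertex with only coloured hairs cancels against the second part of the differential. When a vertex marked $g$ splits into two core vertices, either one or both of them receive the mark $g$.

The inclusion of $\mathcal R$ is a quasi-isomorphism. To see this, filter by the number of core edges and then by the number of coloured hairs. On the graded pieces we have, at each core vertex, the complex of forests with a fixed set of hairs, under splitting of vertices. With at least two hairs this complex is acyclic: a forest with several trees is matched with the single tree obtained by joining them at a new vertex. What remains is a single hair or none, as in $\mathcal R$.

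Let $\gamma$ be the graph obtained from a core by erasing its bivalent vertices. It has a vertex, since $(\ell,j)\neq(1,0)$. Filter $\mathcal R$ by the number of edges of $\gamma$, and then by the number of its unmarked vertices. The graded differential only duplicates a mark onto a new adjacent bivalent vertex. It preserves $\gamma$, its labelling and the marks of its vertices. We may fix these and take coinvariants of $\mathrm{Aut}\,\gamma$ afterwards.

Read the marks along an edge or a passive hair of $\gamma$, including any marks at its end vertices. Divide them into maximal runs of equal marks, comparing neighbours by means of the label of the edge between them. The differential lengthens one run. So the complex is a sum of tensor products, with one factor for each run. A run of $m$ marks is lengthened in $m$ ways, with alternating signs. Unless the run contains both end vertices of an edge, $m$ ranges over all integers $m\geq1$, and the factor is the acyclic complex
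$$\Q\xrightarrow{\ \cong\ }\Q\xrightarrow{\ 0\ }\Q\xrightarrow{\ \cong\ }\cdots.$$
If it contains both end vertices then $m\geq2$, and the cohomology lies in $m=2$.

Thus cohomology occurs only when every run joins two vertices of $\gamma$ and there are no bivalent vertices. There is at least one mark, and $\gamma$ is connected. So all vertices are then marked, and there are no passive hairs. Hence $e\leq3(\ell-1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:colours}]
We use induction on $p$. For $p=0$ the bound holds for every graph, since all valences are at least three. For $p\geq1$, let $\cD'$ be the larger complex in which the last colour need only be used once. There is an exact sequence
$$0\longrightarrow\cD(\ell,j,p)\longrightarrow\cD'\longrightarrow\cD(\ell,j+1,p-1)\longrightarrow0,$$
since in the quotient the single hair of the last colour is passive. Filter $\cD'$ by the number of hairs of the other colours. The graded pieces are finite sums of summands of complexes $\cD^+(\ell,j')$ with $j'\geq j+2(p-1)$. Our hypothesis gives $(\ell,j')\neq(1,0)$. So $H^e\cD'=0$ for $e>3(\ell-1)$, by Lemma \ref{lem:onecolour}. By induction, the quotient has no cohomology for $e>3(\ell-1)+j+2p-1$. The long exact sequence completes the proof.
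\end{proof}

\end{document}
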